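\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem*{theorem*}{Theorem}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\leg}[2]{\left(\frac{#1}{#2}\right)}

\begin{document}

\title{Lower bounds for supersingular primes of elliptic curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We quantify Elkies' theorem that an elliptic curve over $\Q$ has infinitely many supersingular primes. We prove that the number of such primes up to $x$ is at least $(\log x)^{2-\epsilon}$ outside a very sparse set of scales, and at least $\exp(c\log\log x/\log\log\log x)$ for every large $x$. The best published bound valid for every large $x$ was of order $\log\log x$, and it assumed the Generalized Riemann Hypothesis. The proof uses class polynomials of highly composite discriminants, together with the recently established zero-free half-plane for Dirichlet $L$-functions.
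\end{abstract}

\maketitle

\section{Introduction}

The study of supersingular reduction goes back to Deuring \cite{Deuring}. Let $E/\Q$ be an elliptic curve, and let $\pi_0(x)$ be the number of primes $p\le x$ at which $E$ has good supersingular reduction. If $E$ has complex multiplication, then Deuring's criterion shows that half of all primes are supersingular. If it does not, then Serre \cite{Serre} showed that these primes have density zero.

How rare should they be? For curves without complex multiplication, the \emph{Lang--Trotter conjecture} \cite{LT} asserts that there is a constant $C_E>0$ for which
\begin{equation}\label{eq:LT}
\pi_0(x)\sim C_E\frac{\sqrt{x}}{\log x}.
\end{equation}
Fouvry and Murty \cite{FM} proved that (\ref{eq:LT}) holds on average over $E$. For an individual curve, there is an upper bound of Elkies and Murty \cite{Elkies2}, which relies on work of Kaneko \cite{Kaneko}:
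\begin{equation}\label{eq:upper}
\pi_0(x)\ll_E x^{3/4}.
\end{equation}

Lower bounds are much harder to obtain. It was not known that $\pi_0(x)$ is unbounded until Elkies \cite{Elkies1} proved this in 1987. Write $\log_k$ for the $k$-fold iterated logarithm. Fouvry and Murty \cite{FM} made Elkies' argument quantitative, and showed that for every $\delta>0$ and all large $x$,
\[
\pi_0(x)\ge \frac{\log_3x}{(\log_4x)^{1+\delta}}.
\]
They also showed that $\pi_0(x)\gg\log_2x$ along a sequence of $x$ tending to infinity. Assuming the Generalized Riemann Hypothesis, Elkies and Murty obtained
\begin{equation}\label{eq:GRH}
\pi_0(x)\gg\log_2x
\end{equation}
for all large $x$, and on the same hypothesis a positive power of $\log x$ is reached along a sequence (see \cite{Elkies2} and \cite{FM}). The conditional argument has recently been carried over to Shimura curves \cite{Shimura}.

The obstacle to improving (\ref{eq:GRH}) is the cost of finding a \emph{new} prime. Elkies produces a supersingular prime by evaluating a class polynomial for $\Q(\sqrt{-D})$ at the $j$-invariant of $E$, and this prime can be as large as roughly $e^{\sqrt D}$. To be sure that it differs from $N$ known primes, he requires each of them to split in $\Q(\sqrt{-D})$. These are $N$ independent quadratic conditions, so one expects $D$ to be at least $2^N$, whatever is assumed about $L$-functions.

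We exclude the known primes in a different way. A prime $p$ produced from $D$ has the property that $-p$ is a square modulo every prime factor of $D$. One prime factor of $D$ therefore rules out about half of the known primes, and about $\log N$ prime factors rule out all of them. To keep these factors small we use the following recent theorem \cite{OpenAI}, which is our only input that is not classical.

\begin{theorem*}[The quasi-Riemann hypothesis]
No Dirichlet $L$-function has a zero in the half-plane $\operatorname{Re}(s)>7/8$.
\end{theorem*}

Our main theorem says that either $\pi_0(x)$ is almost as large as $(\log x)^2$, or the count at a much smaller scale is almost as large as (\ref{eq:LT}) predicts.

\begin{theorem}\label{thm:main}
Let $E/\Q$ be an elliptic curve, and let $0<\epsilon\le 1/6$. For all sufficiently large $x$, at least one of the following is true:
\begin{enumerate}
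\item We have $\pi_0(x)\ge(\log x)^{2-\epsilon}$.
\item We have $\pi_0(t)\ge t^{1/2-\epsilon}$ for some $t$ in the range
\[
\exp\left(\frac{\epsilon\log_2x}{100\log_3x}\right)\le t\le(\log x)^4.
\]
\end{enumerate}
\end{theorem}

Both alternatives give a lower bound for $\pi_0(x)$ that exceeds every power of $\log_2x$.

\begin{corollary}\label{cor:all}
Let $E/\Q$ be an elliptic curve. For all sufficiently large $x$ we have
\[
\pi_0(x)\ge\exp\left(\frac{\log_2x}{1800\log_3x}\right).
\]
\end{corollary}

The second alternative supplies so many primes that the first one then holds on a long interval. As a result, the first alternative can fail only rarely. To make this precise, we let
\[
\mathcal E_\epsilon:=\{x\ge16:\ \pi_0(x)<(\log x)^{2-\epsilon}\}.
\]

\begin{corollary}\label{cor:most}
Let $E/\Q$ be an elliptic curve, and let $\epsilon>0$.
\begin{enumerate}
\item If $x_1,x_2\in\mathcal E_\epsilon$ are sufficiently large and $x_1<x_2\le\exp(x_1^{1/4})$, then
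\[
\log_3x_2-\log_3x_1\le\log_4x_2+O_\epsilon(1).
\]
\item For large $V$, the set $\{\log_3x:x\in\mathcal E_\epsilon\}\cap[0,V]$ is contained in two intervals of length $\log V+O_\epsilon(1)$.
\end{enumerate}
In particular, $\pi_0(x)\ge(\log x)^{2-\epsilon}$ for almost all $x$, when density is measured in the variable $\log_3x$.
\end{corollary}

\begin{remark}
These bounds remain far from (\ref{eq:LT}), and we do not obtain a power of $\log x$ for \emph{every} large $x$. The loss in Corollary \ref{cor:all} arises because a product of $\log N$ distinct primes is larger than any fixed power of $N$. The exponent $2$ is the natural limit for arguments of this kind, since there are only about $(\log x)^2$ class polynomials of degree at most $\log x$. Any fixed zero-free half-plane for quadratic Dirichlet $L$-functions would give the same results, with other constants in place of $100$ and $1800$.
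\end{remark}

In Section 2, we extend Elkies' construction to composite discriminants, and we show that the discriminants which produce a given prime are values of a single binary quadratic form. Section 3 contains the proofs of Theorem \ref{thm:main} and its corollaries. Section 4 illustrates the method for a curve of conductor $11$.

\section{Class polynomials and supersingular reduction}

Theorem \ref{thm:main} is immediate for curves with complex multiplication, so from now on we assume that $E$ has none. Then its $j$-invariant $j_E$ is not a root of any class polynomial, and in particular $j_E\ne0,1728$. We fix a positive integer $N_0$ which is divisible by $24$, by the primes of bad reduction, and by the primes at which $j_E(j_E-1728)$ is not a unit. We let $\mathcal S$ be the set of supersingular primes of $E$ which do not divide $N_0$. Implied constants may depend on $E$.

\subsection{Class polynomials of composite discriminant}
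Let $D\equiv3\pmod4$ be a positive square-free integer. We define a discriminant $\Delta$ and a function $J$ on $[1,\infty)$ by
\[
(\Delta,J(t)):=
\begin{cases}
\left(-D,\ j\left(\frac{-1+it}{2}\right)\right)&\text{if }j_E<1728,\\[2pt]
\left(-4D,\ j(it)\right)&\text{if }j_E>1728.
\end{cases}
\]
The function $J$ is continuous and strictly monotone, with $J(1)=1728$. Its image is the half-line ending at $1728$ which contains $j_E$. Hence there is a unique real number $T>1$ with $J(\sqrt T)=j_E$.

Let $P_D\in\Z[Y]$ be the class polynomial of the order of discriminant $\Delta$. This order contains $\sqrt{-D}$. We recall some standard facts from \cite{Cox}. The roots of $P_D$ lie in the ring class field $L$ of the order, and the class group $C=\operatorname{Gal}(L/\Q(\sqrt{-D}))$ permutes them simply transitively. Each element $\iota$ of $\operatorname{Gal}(L/\Q)$ outside $C$ acts on $C$ by inversion. The set of roots fixed by $\iota$ is therefore empty or a torsor under $C[2]$. By genus theory,
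\begin{equation}\label{eq:genus}
\#C[2]=2^{\omega(D)-1},
\end{equation}
where $\omega(D)$ is the number of prime factors of $D$.

We call a positive square-free integer $D$ \emph{admissible} if the following hold:
\begin{enumerate}
\item We have $D\equiv-1\pmod{N_0}$.
\item Every prime factor of $D$ is greater than $T$ and is ordinary for $E$.
\item We have $D=mn$, where $m>1$, $n$ is prime, and $1<n/m<T$.
\end{enumerate}
An admissible $D$ is congruent to $7$ modulo $8$, and it has $\omega(D)\ge2$.

\begin{lemma}\label{lem:sign}
If $D$ is admissible, then $P_D(j_E)<0$. Moreover, the numerator of $P_D(j_E)$ has absolute value at most $\exp(O(\sqrt D\log^2D))$.
\end{lemma}

\begin{proof}
For each factorization $D=ab$ with $a<b$ there is a primitive form of discriminant $\Delta$, namely $[a,a,(a+b)/4]$ if $\Delta=-D$ and $[a,0,b]$ if $\Delta=-4D$. The corresponding root of $P_D$ is $J(\sqrt{b/a})$. This gives $2^{\omega(D)-1}$ distinct real roots, and by (\ref{eq:genus}) there are no others.

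Since $n>m$, every such factorization has the form $b=nd$, $a=m/d$ with $d\mid m$. If $d=1$, then $1<b/a<T$. If $d>1$, then $b/a>d^2>T$. So exactly one real root lies between $1728$ and $j_E$, and the remaining ones lie on the other side of $j_E$. The number of real roots is even, so an odd number of them lie on each side of $j_E$. Hence $P_D(j_E)<0$.

A reduced form with first coefficient $a$ has $a\le2\sqrt D$, and it gives a root of absolute value $O(e^{\pi\sqrt{|\Delta|}/a})$. Since $D$ is square-free, there are $O(2^{\omega(a)})$ such forms for each $a$. Thus the logarithm of the absolute value of the numerator is
\[
\ll\sum_{a\le2\sqrt D}2^{\omega(a)}\frac{\sqrt D}{a}\ll\sqrt D\log^2D.\qedhere
\]
\end{proof}

The next lemma is the analogue for composite $D$ of the congruences used in \cite{Elkies1}.

\begin{lemma}\label{lem:square}
Suppose that $\omega(D)\ge2$, and let $\ell\ge5$ be a prime factor of $D$. Then $P_D$ is a square in $\F_\ell[Y]$.
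\end{lemma}

\begin{proof}
Fix an embedding of $L$ in $\overline\Q_\ell$. The prime $\ell$ ramifies in $\Q(\sqrt{-D})$, and $L/\Q(\sqrt{-D})$ is unramified above $\ell$. So the inertia group has order $2$, and its generator $\iota$ lies outside $C$. Two roots which are exchanged by $\iota$ have the same reduction. By (\ref{eq:genus}), the number of roots fixed by $\iota$ is even. We claim that each of them reduces to $1728$.

A fixed root $j_0$ lies in $\Q_\ell^{\mathrm{ur}}$. Let $A/\Q_\ell^{\mathrm{ur}}$ be an elliptic curve with invariant $j_0$, and let $\alpha$ be an endomorphism of $A$ with $\alpha^2=-D$. Let $\sigma$ be an element of the absolute inertia group which lifts $\iota$. Since $\alpha$ multiplies the invariant differential by a square root of $-D$, conjugation by $\sigma$ sends $\alpha$ to $-\alpha$, and so does conjugation by $\sigma^3$.

The curve $A$ has potentially good reduction. By \cite[Theorem 2]{ST}, inertia acts on its $2$-adic Tate module through the automorphism group of the reduced curve. If $j_0$ does not reduce to $1728$, then this group is cyclic of order $2$ or $6$. In that case $\sigma^3$ acts as $\pm1$, and so it commutes with $\alpha$. This contradiction proves the claim.

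It follows that $P_D$ reduces to the square of a monic polynomial over $\overline\F_\ell$. The monic square root is unique, so its coefficients lie in $\F_\ell$.
\end{proof}

\subsection{Binary forms attached to supersingular primes}
Let $p\in\mathcal S$, let $E_p$ be the reduction of $E$ modulo $p$, and let $\phi$ be its Frobenius endomorphism. Since $p\ge5$, we have $\phi^2=-p$. The ring $\End(E_p)$ of geometric endomorphisms is a maximal order in the quaternion algebra ramified at $p$ and $\infty$. We define
\[
\Lambda_p:=\{\beta\in\End(E_p):\ \beta\phi=-\phi\beta\}.
\]
This is the orthogonal complement of $\Z[\phi]$ with respect to the degree, so it is a positive definite lattice of rank $2$. We say that $\Lambda_p$ \emph{represents} $D$ if it contains an element of degree $D$. The connection between supersingular curves over $\F_p$ and binary forms is classical (see \cite{Ibukiyama} and \cite{Kaneko}).

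The following lemma is Elkies' argument \cite{Elkies1}, with the additional information that the prime it produces comes with a vector in $\Lambda_p$.

\begin{lemma}\label{lem:detect}
If $D$ is admissible, then there is a prime $p\in\mathcal S$ with $\log p\ll\sqrt D\log^2D$ such that $\Lambda_p$ represents $D$.
\end{lemma}

\begin{proof}
We consider the Hilbert symbols $(P_D(j_E),-D)_v$. By Lemma \ref{lem:sign}, the symbol at infinity is $-1$. At the primes dividing $N_0$ the symbol is $1$, because $-D$ is a local square there.

Suppose that $\ell\mid D$. The roots of $P_D$ are supersingular modulo $\ell$ by Deuring's criterion, while $E$ is ordinary at $\ell$. So $P_D(j_E)$ is an $\ell$-adic unit. It is a square modulo $\ell$ by Lemma \ref{lem:square}, and therefore the symbol at $\ell$ is $1$.

By the product formula, the symbol is $-1$ at some prime $p\nmid N_0D$. This means that $p$ is inert in $\Q(\sqrt{-D})$ and that $\operatorname{ord}_pP_D(j_E)$ is odd. As $j_E$ is $p$-integral, $p$ divides the numerator of $P_D(j_E)$, and Lemma \ref{lem:sign} gives the bound on $p$.

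The inert prime $p$ splits completely in $L/\Q(\sqrt{-D})$, so all roots of $P_D$ lie in the unramified quadratic extension of $\Q_p$. A pair of conjugate roots makes an even contribution to $\operatorname{ord}_pP_D(j_E)$. Hence there is a root $j_0\in\Z_p$ with $j_0\equiv j_E\pmod p$.

Since $p\nmid N_0$, we have $j_0\not\equiv0,1728\pmod p$. So there is an elliptic curve $A/\Q_p$ with good reduction and invariant $j_0$. It has an endomorphism $\alpha$ with $\alpha^2=-D$, which is defined over $\Q_p(\sqrt{-D})$ and whose conjugate is $-\alpha$. The reduction of $\alpha$ therefore anticommutes with the Frobenius endomorphism of the reduction of $A$.

The reduction of $A$ is isomorphic to $E_p$ over $\overline\F_p$. The only automorphisms of $E_p$ are $\pm1$, so this isomorphism carries Frobenius to plus or minus Frobenius. Thus $E_p$ has an endomorphism of degree $D$ which anticommutes with its Frobenius. In particular $\End(E_p)$ is not commutative, so $p\in\mathcal S$ and $\Lambda_p$ represents $D$.
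\end{proof}

We now bound the number of discriminants for which a single prime can account. The first part of the next lemma is a form of the inequality of Kaneko and Elkies (see \cite{Kaneko} and \cite{Elkies2}).

\begin{lemma}\label{lem:count}
Let $p\in\mathcal S$ and $X\ge1$. Let $M$ be a product of $k$ distinct primes, none of which divides $2p$.
\begin{enumerate}
\item If $p>4X^2$, then $\Lambda_p$ represents at most one square-free integer up to $X$.
\item If $\leg{-p}{\ell}=-1$ for some prime $\ell\mid M$, then $\Lambda_p$ represents no square-free multiple of $M$.
\item The number of square-free multiples of $M$ up to $X$ which are represented by $\Lambda_p$ is
\[
\ll2^k\left(1+\frac{X}{M\sqrt p}\right),
\]
where the implied constant is absolute.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\langle\ ,\ \rangle$ be the bilinear form with $\langle\beta,\beta\rangle=\deg\beta$. Suppose that $\beta,\gamma\in\Lambda_p$ are linearly independent. Their product commutes with $\phi$, so $\beta\gamma=a+b\phi$ with $a,b\in\Q$. Here $a=-\langle\beta,\gamma\rangle$, because $\gamma$ has trace zero. Since $2a$ is an integer, $2b\phi$ is an endomorphism. Its degree $4b^2p$ is then an integer, which forces $2b\in\Z$. Taking degrees gives
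\begin{equation}\label{eq:gram}
\deg\beta\,\deg\gamma-\langle\beta,\gamma\rangle^2=b^2p\ge p/4,
\end{equation}
as the left side is positive. If $p>4X^2$, then all vectors of degree at most $X$ therefore lie on one line. The degrees on a line are the square multiples of one integer, and at most one of these is square-free. This proves (1).

Let $\ell\mid M$. The degree form on $\End(E_p)\otimes\Z_\ell$ is the determinant form on $M_2(\Z_\ell)$, which is a sum of two hyperbolic planes. The sublattice $\Z_\ell[\phi]$ is unimodular of determinant $p$. So its complement $\Lambda_p\otimes\Z_\ell$ is also unimodular, of determinant $p$ up to squares. It follows that $\Lambda_p/\ell\Lambda_p$ has two isotropic lines if $\leg{-p}{\ell}=1$, and none otherwise. A vector whose degree is a square-free multiple of $\ell$ is nonzero and isotropic modulo $\ell$. This proves (2).

The same reasoning shows that the vectors relevant to (3) lie in a union of at most $2^k$ sublattices of index $M$. By (\ref{eq:gram}), each of these has covolume at least $M\sqrt p/2$. If the vectors of degree at most $X$ in such a sublattice are collinear, then they give at most one square-free value. Otherwise, Pick's theorem applied to their convex hull shows that there are $O(X/(M\sqrt p))$ of them. This proves (3).
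\end{proof}

\section{Proofs of Theorem \ref{thm:main} and Corollaries}

\subsection{Proof of Theorem \ref{thm:main}}
We need the following standard consequence of the quasi-Riemann hypothesis. If $\chi$ is a primitive nonprincipal character of conductor $q$, then for $z\ge2$ we have
\begin{equation}\label{eq:primes}
\sum_{\substack{z<\ell\le2z\\ \ell\text{ prime}}}\chi(\ell)\log\ell\ll z^{7/8}\log^2(qz),
\end{equation}
with an absolute implied constant. This follows from the explicit formula truncated at height $z$ (see Chapter 19 of \cite{Davenport}), since every nontrivial zero has real part between $1/8$ and $7/8$.

In the rest of the proof $x$ is large, and implied constants may depend on $\epsilon$ as well as $E$. We set
\[
X:=\frac{(\log x)^2}{(\log_2x)^6},\qquad z:=(\log X)^{20},\qquad k:=\left\lfloor\frac{\epsilon\log X}{3\log(4z)}\right\rfloor.
\]
Then we have
\begin{equation}\label{eq:k}
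(4z)^k\le X^{\epsilon/3},\qquad k\sim\frac{\epsilon\log_2x}{30\log_3x}.
\end{equation}
Note that $\sqrt X\log^2X=o(\log x)$. So for admissible $D\le X$, the prime given by Lemma \ref{lem:detect} is at most $x$.

\medskip
\noindent\emph{Choosing the small prime factors.}
Let $\mathcal L$ be the set of ordinary primes in $(z,2z]$. By (\ref{eq:upper}) and the prime number theorem, $\#\mathcal L\sim z/\log z$. Suppose that $p\in\mathcal S$ and $p\le4X^2$. For the quadratic character of $\Q(\sqrt{-p})$, the right side of (\ref{eq:primes}) is $O(z(\log X)^{-1/2})$. Hence, uniformly in $p$, the proportion of $\ell\in\mathcal L$ with $\leg{-p}{\ell}=1$ is at most $\frac12+o(1)$, which is less than $2^{-1+\epsilon}$.

Let $M$ be the product of the primes in a uniformly random $k$-element subset of $\mathcal L$. Then $M$ is coprime to $2p$ for every $p\in\mathcal S$, and $2^kM\le X^{\epsilon/3}$. For $p\in\mathcal S$ with $p\le4X^2$, we have
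\begin{equation}\label{eq:survive}
\operatorname{Prob}\left(\leg{-p}{\ell}=1\text{ for all }\ell\mid M\right)\le2^{-(1-\epsilon)k}.
\end{equation}

\medskip
\noindent\emph{A family of discriminants.}
Put $W:=\frac12\sqrt{X/T}$. For each $M$, let $\mathcal D_M$ be the set of integers $D=Mrn$, where $r$ and $n$ are ordinary primes satisfying
\[
\frac WM<r\le\frac{2W}M,\qquad Mr<n<TMr,\qquad Mrn\equiv-1\pmod{N_0}.
\]
Since $M\le X^{1/18}$, we have $n>r>X^{1/3}>2z$. So every $D\in\mathcal D_M$ is square-free and determines the pair $(r,n)$. It is admissible, with $m=Mr$, and it satisfies $D\le4TW^2=X$.

By (\ref{eq:upper}) and the prime number theorem for progressions to the fixed modulus $N_0$, there are $\gg W/(M\log X)$ choices for $r$. For each of these there are $\gg W/\log X$ choices for $n$. Therefore, uniformly in $M$,
\begin{equation}\label{eq:family}
\#\mathcal D_M\gg\frac{X}{M\log^2X}.
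\end{equation}

\medskip
\noindent\emph{Covering the family.}
For $p\in\mathcal S$, let $b_p(M)$ be the proportion of the elements of $\mathcal D_M$ which are represented by $\Lambda_p$. Lemma \ref{lem:detect} tells us that for every $M$,
\begin{equation}\label{eq:cover}
\sum_{p\in\mathcal S,\ p\le x}b_p(M)\ge1.
\end{equation}
If $p>4X^2$, then Lemma \ref{lem:count}(1) and (\ref{eq:family}) give $b_p(M)\ll X^{\epsilon/3-1}\log^2X$. If $p\le4X^2$, then Lemma \ref{lem:count}(3) and (\ref{eq:family}) give
\[
b_p(M)\ll\min\left(1,\frac B{\sqrt p}\right)+X^{\epsilon/3-1}\log^2X,\qquad\text{where }B:=2^k\log^2X.
\]
In the latter case, Lemma \ref{lem:count}(2) also shows that $b_p(M)=0$ unless the event in (\ref{eq:survive}) occurs. Averaging (\ref{eq:cover}) over $M$, we obtain
\begin{equation}\label{eq:main}
1\ll2^{-(1-\epsilon)k}\sum_{p\in\mathcal S,\ p\le4X^2}\min\left(1,\frac B{\sqrt p}\right)+\pi_0(x)X^{\epsilon/3-1}\log^2X.
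\end{equation}

Now suppose that both alternatives of the theorem are false. Since $X=(\log x)^{2-o(1)}$, the failure of (1) shows that the last term of (\ref{eq:main}) is at most $(\log x)^{-\epsilon/3+o(1)}$. This tends to $0$.

Let $y:=2^{k/2}$. Since $\frac{\log2}{60}>\frac1{100}$, it follows from (\ref{eq:k}) that $y$ exceeds the lower endpoint of the range in (2). We also have $4X^2\le(\log x)^4$. So the failure of (2) gives $\pi_0(t)<t^{1/2-\epsilon}$ whenever $y\le t\le4X^2$. We bound the contribution of the primes up to $y$ trivially, and we divide the others into dyadic ranges. This gives
\[
\sum_{p\in\mathcal S,\ p\le4X^2}\min\left(1,\frac B{\sqrt p}\right)\ll y+\sum_{i\ge0}2^{i(1/2-\epsilon)}\min\left(1,\frac B{2^{i/2}}\right)\ll y+B^{1-2\epsilon}.
\]
The first term of (\ref{eq:main}) is therefore
\[
\ll2^{-(1/2-\epsilon)k}+2^{-\epsilon k}\log^2X.
\]
This also tends to $0$, because $k\gg\log X/\log_2X$. For large $x$ this contradicts (\ref{eq:main}). \qed

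\subsection{Proof of Corollary \ref{cor:all}}
We apply Theorem \ref{thm:main} with $\epsilon=1/6$. The first alternative gives more than is claimed. In the second alternative we have $t\le x$, and so
\[
\pi_0(x)\ge\pi_0(t)\ge t^{1/3}\ge\exp\left(\frac{\log_2x}{1800\log_3x}\right).
\]
\qed

\subsection{Proof of Corollary \ref{cor:most}}
The set $\mathcal E_\epsilon$ grows as $\epsilon$ decreases, so we may assume that $\epsilon\le1/6$. Let $x_1$ and $x_2$ be as in (1). Since $x_2\in\mathcal E_\epsilon$, the second alternative of Theorem \ref{thm:main} holds at $x_2$. It provides a number $t\le(\log x_2)^4\le x_1$ with $\pi_0(t)\ge t^{1/3}$. Since $x_1\in\mathcal E_\epsilon$, we find that
\[
(\log x_1)^2>\pi_0(x_1)\ge t^{1/3}\ge\exp\left(\frac{\epsilon\log_2x_2}{300\log_3x_2}\right).
\]
Taking logarithms twice proves (1).

For (2), suppose that $x_1<x_2$ lie in $\mathcal E_\epsilon$ and that
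\[
\log(V+2)\le\log_3x_1<\log_3x_2\le V.
\]
Then $\log x_1\ge e^{V+2}\ge4\log_2x_2$, and so $x_2\le\exp(x_1^{1/4})$. For large $V$, part (1) now gives $\log_3x_2-\log_3x_1\le\log V+O_\epsilon(1)$. Thus the part of the set which lies in $[\log(V+2),V]$ has diameter at most $\log V+O_\epsilon(1)$. The rest of the set lies in $[0,\log(V+2)]$. \qed

\section{Examples}

The parameters in Section 3 are far too large for computation, but the lemmas of Section 2 can be seen at work for small discriminants. Let $E$ be the curve $y^2+y=x^3-x^2$ of conductor $11$, for which $j_E=-4096/11$.

\begin{example}
Take $D=15$. This value is too small to be admissible, but it shows the same behavior. We have
\[
P_{15}(Y)=Y^2+191025\,Y-121287375.
\]
Modulo $5$ this is $Y^2$, in agreement with Lemma \ref{lem:square}. The factorizations $15=3\cdot5$ and $15=1\cdot15$ give the real roots $632.8\ldots$ and $-191657.8\ldots$, which lie on opposite sides of $j_E$. Accordingly, the value
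\[
P_{15}(j_E)=-\frac{29\cdot802269571}{11^2}
\]
is negative. The prime $29$ is inert in $\Q(\sqrt{-15})$, and it divides the numerator exactly once. So $29$ is supersingular and $\Lambda_{29}$ represents $15$. As Lemma \ref{lem:count}(2) requires, $-29$ is a square modulo both $3$ and $5$.
\end{example}

\begin{example}
The odd supersingular primes of $E$ below $1000$ are $19$, $29$, $199$, $569$ and $809$. Making all of them split in $\Q(\sqrt{-D})$ imposes five quadratic conditions on $D$. On the other hand, we have
\[
\leg{-19}{3}=\leg{-199}{3}=-1,\qquad\leg{-29}{7}=\leg{-569}{7}=\leg{-809}{7}=-1.
\]
By the argument of Lemma \ref{lem:count}(2), none of the five lattices represents a square-free multiple of $21$. Two prime factors of $D$ thus exclude all five primes.
\end{example}

\end{document}
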